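\documentclass[11pt]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathcal E}
\newcommand{\SR}{\mathcal{SR}}
\newcommand{\Cant}{\mathfrak C}
\newcommand{\pT}[1]{\ensuremath{(\mathrm T_{#1})}}
\newcommand{\pF}[1]{\ensuremath{(\mathrm F_{#1})}}

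\title{Banach property $(\mathrm T)$ does not imply\\ the fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Delorme's theorem fails for the class of superreflexive Banach spaces. For every $\varepsilon>0$ we construct a finitely generated group which has property \pT{X} of Bader, Furman, Gelander and Monod for \emph{every} superreflexive space $X$, and which nevertheless acts on a Hilbert space by affine $(1+\varepsilon)$-Lipschitz maps with unbounded orbits. For $1<p<\infty$, $p\neq2$, we obtain groups with the same rigidity which act by affine isometries and with unbounded orbits on a quotient of $L^p$. Along the way we prove that the Brin--Thompson groups $dV$, $d\geq2$, have the fixed point property for all superreflexive spaces.
\end{abstract}

\section{Introduction}

Property $(\mathrm T)$ goes back to Kazhdan's work \cite{Kaz} on lattices of higher rank, and it can be looked at in two ways. It is a statement about linear actions: a unitary representation with almost invariant vectors must fix a non-zero vector. It is also a statement about affine actions: by the theorem of Delorme \cite{Del} and Guichardet \cite{Gui}, a countable group has property $(\mathrm T)$ if and only if each of its affine isometric actions on a Hilbert space has a fixed point. Much of the theory rests on passing between the two; see \cite{BHV}.

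Bader, Furman, Gelander and Monod \cite{BFGM} formulated both conditions for an arbitrary class $\E$ of Banach spaces, as property \pT{\E} and property \pF{\E}. Guichardet's implication, from \pF{\E} to \pT{\E}, holds for every class. Delorme's implication fails for the class of $L^p$-spaces when $p$ is large, since \pT{L^p} is equivalent to Kazhdan's property \cite{BFGM} while hyperbolic groups act properly on $\ell^p$ \cite{Yu}. This, however, only shows that \pT{L^p} is a weak hypothesis. Delorme's proof does not stay in the given space either: it exponentiates an affine action to a linear representation on a Fock space. The natural question is therefore whether an affine action on a superreflexive space can be exponentiated on \emph{some} superreflexive space, however bad its modulus of convexity. Writing $\SR$ for the class of all superreflexive spaces:
\begin{center}
\emph{Does property \pT{\SR} imply property \pF{\SR}?}
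\end{center}

Higher rank lattices have both properties, by work of Lafforgue \cite{Laf1,Laf2}, Liao \cite{Liao}, Oppenheim \cite{Opp}, and de Laat and de la Salle \cite{dLdlS}. A positive answer would have been of use there: for $\mathrm{SL}_3(\Z)$, property \pT{\SR} was established in \cite{Opp}, and property \pF{\SR} only afterwards in \cite{dLdlS}. In general, de la Salle \cite{dlS} characterized fixed point properties by a version of \pT{\E} for representations which are allowed to grow slowly. To our knowledge, no group was known to separate \pT{\E} from \pF{\E}, either for $\E=\SR$ or for the class of spaces isomorphic to a Hilbert space studied in \cite{Ver,DV}.

The question also has a Banach algebraic side. Elki\ae r and Pooya \cite{EP} introduced property \pT{\E} for Banach algebras in terms of almost central vectors in bimodules, and proved that a group $G$ has \pT{\E} precisely when its symmetrized pseudofunction algebra $F^*_\E(G)$ does. For Hilbert spaces, Delorme's theorem then says that property $(\mathrm T)$ of $C^*(G)$ forces every derivation from $\CC G$ into a Hilbert bimodule to be inner. One would like to know whether the Banach algebraic property has cohomological consequences of this kind.

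In this article we answer these questions in the negative. Property \pT{\SR} does not even give fixed points on small perturbations of a Hilbert space.

\begin{introthm}[Theorem \ref{thm:hilbert}]\label{A}
For every $\varepsilon>0$ there is a finitely generated group $G$ such that
\begin{enumerate}[(i)]
\item $G$ has property \pT{X} for every superreflexive Banach space $X$,
\item $G$ acts on a Hilbert space by affine $(1+\varepsilon)$-Lipschitz maps with unbounded orbits.
\end{enumerate}
\end{introthm}

The group has to depend on $\varepsilon$, by a theorem of Fisher and Margulis \cite{FM}. It follows from (ii) that $G$ does not have Lafforgue's strong property $(\mathrm T)$, even for Hilbert spaces. The same phenomenon occurs for isometric actions on classical spaces.

\begin{introthm}[Theorem \ref{thm:quotient}]\label{B}
Let $1<p<\infty$, $p\neq2$. There is a finitely generated group with property \pT{\SR} which acts by affine isometries and with unbounded orbits on a quotient of $L^p[0,1]$.
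\end{introthm}

For $1<p<2$, every Kazhdan group has the fixed point property on \emph{subspaces} of $L^p$ (Theorem 1.3 in \cite{BFGM}). Theorem \ref{B} shows that this does not extend to quotients. For property \pT{X} on subspaces and quotients of $L^p$, see \cite{BFGM,Che}.

\begin{introcor}[Corollary \ref{cor:algebra}]\label{C}
Let $\E$ be a class of complex superreflexive spaces. Assume that $\E$ contains all spaces $(1+\varepsilon)$-isomorphic to a Hilbert space, for some $\varepsilon>0$, or all quotients of $L^p[0,1]$, for some $p\in(1,\infty)\setminus\{2\}$. Then there is a finitely generated group $G$ with property \pT{\E} and without property \pF{\E}. The algebra $F^*_\E(G)$ has property \pT{\E}, but some derivation from $\CC G$ into an essential $F^*_\E(G)$-bimodule in $\E$ is not a pointwise limit of inner derivations.
\end{introcor}

We do not know whether \pT{\SR} implies the fixed point property on $L^p$ itself. Here we obtain a counterexample for Pisier's class of uniformly curved spaces. This class contains every space isomorphic to a subspace of a quotient of a commutative or non-commutative $L^r$-space, $1<r<\infty$.

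\begin{introthm}[Theorem \ref{thm:curved}]\label{D}
Let $2<p<\infty$. There is a finitely generated group which has property \pT{X} for every uniformly curved space $X$ and which acts by affine isometries and with unbounded orbits on $L^p[0,1]$.
\end{introthm}

All our examples are semidirect products $A\rtimes\Gamma$, where $A$ acts by translations and $\Gamma$ acts linearly. The group $\Gamma$ must be very rigid and at the same time have very transitive representations. We use the Brin--Thompson groups $dV(\Lambda)$ with labels in a group $\Lambda$, for which we prove the following.

\begin{introthm}[Theorem \ref{thm:brin}]\label{E}
For every $d\geq2$ and every finitely generated group $\Lambda$, the group $dV(\Lambda)$ has property \pF{\SR}. In particular, so does $dV$.
\end{introthm}

This strengthens the recent theorem of Fournier-Facio, Sauer and Schesler \cite{FSS} that the higher Brin--Thompson groups are Kazhdan. We borrow from them the idea of passing to an ultralimit of actions of a sequence of groups, based at points of minimal displacement and compatible with finite groups of symmetries.

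The mechanism behind Theorems \ref{A} and \ref{B} is as follows. We arrange that $A$ contains vectors $a$, $x_i$, $y_j$ such that $x_i+y_j$ lies in the $\Gamma$-orbit of $a$ when $i\leq j$, and in that of $\lambda a$ when $i>j$, where $\lambda>1$. A norm can tell these two cases apart. A matrix coefficient of an isometric representation on a reflexive space cannot, by Grothendieck's double limit criterion. Hence a $\Gamma$-invariant vector which is almost fixed by $a$ is almost fixed by all the elements $\lambda^na$, and we deduce that it is close to an invariant vector. Norms depending on the order of the indices are those which are not stable in the sense of Krivine and Maurey \cite{KM}. Instability has been used before as an obstruction to uniform embeddings \cite{Ray} and to reflexive representations of topological groups \cite{FG}.

Section 2 collects preliminaries. Theorem \ref{E} is proved in Section 3. In Section 4 we construct the groups $A\rtimes\Gamma$, give a criterion for them to have property \pT{\SR}, and prove Theorem \ref{D}. Section 5 contains the proofs of Theorems \ref{A} and \ref{B} and of Corollary \ref{C}.

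\section{Preliminaries}

\subsection{Property \pT{\E} and property \pF{\E}}

All groups are countable and discrete. For a representation $\pi$ of $G$ on a Banach space $X$, we denote by $X^G$ the space of invariant vectors. The representation has \emph{almost invariant vectors} if there are unit vectors $\xi_n$ with $\|\pi(g)\xi_n-\xi_n\|\to0$ for all $g\in G$.

\begin{defn}[\cite{BFGM}]
The group $G$ has \emph{property} \pT{X} if, for every isometric representation of $G$ on $X$, the representation on $X/X^G$ has no almost invariant vectors. It has \emph{property} \pF{X} if every action of $G$ on $X$ by affine isometries has a fixed point. It has property \pT{\E}, respectively \pF{\E}, if this holds for all $X\in\E$.
\end{defn}

In proving these properties we may, and shall, regard $X$ as a real space. We call $X$ \emph{ucus} if it is uniformly convex and uniformly smooth. The following statements are Theorem 1.3(1), Proposition 2.3 and Proposition 2.6 in \cite{BFGM}.

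\begin{prop}\label{prop:BFGM}
\begin{enumerate}[(i)]
\item Property \pF{X} implies property \pT{X}.
\item A uniformly bounded representation on a superreflexive space is isometric for an equivalent ucus norm.
\item If $H$ acts by linear isometries on a ucus space $X$, then $X$ is the direct sum of $X^H$ and the annihilator of $(X^*)^H$.
\end{enumerate}
\end{prop}

\begin{rk}\label{rk:weak}
Let $\E\subset\SR$ be closed under isomorphisms and under passing to closed subspaces. By (ii) and (iii), in order to prove \pT{\E} it suffices to show that every isometric representation with almost invariant vectors on a ucus space in $\E$ has a non-zero invariant vector.
\end{rk}

\subsection{Projections onto invariant vectors}

Let $\pi$ be an isometric representation of $G$ on a ucus space $X$. For a subgroup $H$, let $Q_H$ be the projection onto $X^H$ given by Proposition \ref{prop:BFGM}(iii). Its adjoint is the corresponding projection for the dual representation. It commutes with every operator that commutes with $\pi(H)$, and $\pi(g)Q_H\pi(g)^{-1}=Q_{gHg^{-1}}$.

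Since $Q_H\pi(h)=Q_H$ for $h\in H$, the projection is constant on the closed convex hull of an orbit $\pi(H)\xi$. The unique element of minimal norm in this hull is $H$-invariant, so it equals $Q_H\xi$. Consequently $\|Q_H\xi\|\leq\|\xi\|$, with equality only if $Q_H\xi=\xi$. It also follows that $Q_{H'}Q_H=Q_{H'}$ when $H\subset H'$, and that $Q_{HH'}=Q_HQ_{H'}$ when $H$ and $H'$ commute.

\begin{lem}\label{lem:compress}
Let $\xi\in X$, and let $H\subset H'$ be subgroups of $G$ which are conjugate by an element fixing $\xi$. Then $Q_H\xi=Q_{H'}\xi$.
\end{lem}
\begin{proof}
By conjugation, $Q_H\xi$ has the same norm as $Q_{H'}\xi=Q_{H'}Q_H\xi$.
\end{proof}

\subsection{Labelled Brin--Thompson groups}

Let $\Cant=\{0,1\}^{\N}$, where $\N=\{1,2,\dots\}$, and let $\Omega=\Cant^d$. A \emph{brick} in $\Omega\times\N$ is a set $w_1\Cant\times\dots\times w_d\Cant\times\{i\}$, where $w_1,\dots,w_d$ are finite words. Replacing the prefixes and the index gives a \emph{canonical map} between any two bricks. A homeomorphism between compact open sets is \emph{admissible} if its domain has a finite partition into bricks on each of which it is canonical. Any two non-empty compact open sets can be cut into the same number of bricks, and so there is an admissible map between them. In particular, an admissible map between two proper clopen subsets of a compact open set $U$ extends to an admissible homeomorphism of $U$.

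Let $V_U$ be the group of admissible homeomorphisms of $U$. Given a group $\Lambda$, write $C(U,\Lambda)$ for the group of locally constant functions, and set
\[
\Gamma_U=C(U,\Lambda)\rtimes V_U.
\]
Extending maps by the identity and functions by the neutral element, we have $\Gamma_U\subset\Gamma_{U'}$ for $U\subset U'$. The groups of disjoint sets commute. All the groups $\Gamma_U$ with $U\neq\emptyset$ are conjugate in their union $\Gamma_\infty$. Identifying $\Omega$ with $\Omega\times\{1\}$, the group $V_\Omega$ is Brin's group $dV$, and we put $dV(\Lambda)=\Gamma_\Omega$. We shall use that $dV$ is finitely generated and perfect \cite{Bri1,Bri2,HM}.

\begin{lem}\label{lem:generation}
Let $\Lambda$ be finitely generated.
\begin{enumerate}[(i)]
\item The group $dV(\Lambda)$ is finitely generated and perfect.
\item If $U\cap U'\neq\emptyset$, then $\Gamma_U$ and $\Gamma_{U'}$ generate $\Gamma_{U\cup U'}$.
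\end{enumerate}
\end{lem}
\begin{proof}
(i) For $l\in\Lambda$ and a non-empty proper clopen set $B\subset\Omega$, let $l_B$ be the function equal to $l$ on $B$ and trivial elsewhere. These functions generate $C(\Omega,\Lambda)$, and for fixed $l$ they are all conjugate under $dV$. This gives finite generation. Since $l_B=l_{B'}l_{B''}$ when $B=B'\sqcup B''$, they vanish in the abelianization.

(ii) The subgroup generated clearly contains $C(U\cup U',\Lambda)$. Let $g\in V_{U\cup U'}$ and $D=U\setminus U'$. We multiply $g$ on the left by elements of $V_U$ and $V_{U'}$. As $gD\neq U\cup U'$, we can first use $V_U$ to arrange that $gD$ does not contain $U'$. We then use $V_{U'}$ to move $gD\cap U'$ into a proper subset of $U\cap U'$. Now $D$ and $gD$ are proper subsets of $U$, so $g|_D$ extends to some $g'\in V_U$, and $g'^{-1}g\in V_{U'}$.
\end{proof}

\section{Property \pF{\SR} for labelled Brin--Thompson groups}

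In this section we prove Theorem \ref{E}. Starting from an action without fixed point, we construct an action of $\Gamma_\infty$ in which disjointly supported subgroups do not interact. We show that every $\Gamma_U$ has bounded orbits for this action, and that this contradicts the way in which the base point was chosen.

Fix $d\geq2$ and a finitely generated group $\Lambda$. For a finite set $I\subset\N$ we abbreviate $\Gamma_{\Omega\times I}$ to $\Gamma_I$, and $Q_{\Gamma_I}$ to $Q_I$. Let $[n]=\{1,\dots,n\}$, let $W_n\subset\Gamma_{[n]}$ be the symmetric group permuting the $n$ copies of $\Omega$, and let $W=\bigcup_nW_n$. Fix a finite symmetric generating set $S$ of $\Gamma_{\{1,2\}}$. By Lemma \ref{lem:generation}(ii), if $|I|\geq2$ then $\Gamma_I$ is generated by the sets $wSw^{-1}$ with $w\in W$ and $w\{1,2\}\subset I$. For an affine isometric action we put
\[
\delta(x)=\sum_{s\in S}\|sx-x\|.
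\]
This function is convex and $2|S|$-Lipschitz, and it is invariant under every group element commuting with $S$.

A finitely supported probability measure $\mu$ acts by the affine $1$-Lipschitz map $\mu x=\sum_g\mu(g)\,gx$. We call such a measure on $\Gamma_{\{1,3\}}$ \emph{balanced} if it is invariant under conjugation by the transposition $(1\,3)$. A balanced measure has a well-defined copy $\mu_I$ on $\Gamma_I$ for each two-element set $I$, obtained by conjugating with any $w\in W$ that maps $\{1,3\}$ onto $I$.

\subsection{The limiting action}

\begin{prop}\label{prop:limit}
Suppose that $dV(\Lambda)$ acts by affine isometries and without fixed point on a ucus space $X$. Then $\Gamma_\infty$ has an affine isometric action on a ucus space $Y$, with linear part $\pi$, and there is a point $o\in Y$ such that, writing $b(g)=go-o$:
\begin{enumerate}[(i)]
\item $o$ is fixed by $W$,
\item $\pi(h)b(g)=b(g)$ whenever $g\in\Gamma_I$, $h\in\Gamma_J$ and $I\cap J=\emptyset$,
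\item $\delta(\mu_{\{1,3\}}\mu_{\{2,4\}}o)\geq1$ for every balanced measure $\mu$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $n\geq4$ be even. Since $\Gamma_{[n]}\cong dV(\Lambda)$, this group acts on $X$ without fixed point. The set $Z_n$ of $W_n$-fixed points is a non-empty closed affine subspace, and $\delta>0$ on $Z_n$. There is $x_n\in Z_n$ such that
\[
\delta(y)\geq(1-\tfrac1n)\,\delta(x_n)\qquad\text{for all }y\in Z_n\text{ with }\|y-x_n\|\leq n^2\delta(x_n).
\]
Indeed, otherwise we could find successively points of $Z_n$ along which $\delta$ decreases geometrically and which form a Cauchy sequence, and $\delta$ would vanish at the limit.

Let $X_n$ be the space $X$ with origin $x_n$, rescaled so that $\delta(x_n)=1$. If $y\in X_n$ and $\|y-x_n\|\leq n^2$, we may apply the inequality to the barycentre of $W_ny$. By convexity,
\begin{equation}\label{eq:minimal}
\frac1{n!}\sum_{w\in W_n}\delta(wy)\geq1-\frac1n.
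\end{equation}
Each $g\in\Gamma_\infty$ is a word in $S\cup W$, so $\|gx_n-x_n\|$ is defined for large $n$ and is bounded. Hence $\Gamma_\infty$ acts on the ultraproduct $Y$ of the spaces $X_n$ along a free ultrafilter. The space $Y$ is ucus, and the point $o=(x_n)$ satisfies (i) and $\delta(o)=1$.

(ii) Assume first that $h\in\Gamma_J$ with $J\cap\{1,2\}=\emptyset$, and put $y_n=\frac12(x_n+hx_n)$. If $w\in W_n$ and $wJ\cap\{1,2\}=\emptyset$, then $w=w'w''$, where $w'$ fixes $1$ and $2$ and $w''$ fixes $J$ pointwise. As $w''$ fixes $y_n$ and $w'$ commutes with $S$, we get $\delta(wy_n)=\delta(y_n)$. The remaining permutations have proportion at most $2|J|/n$, and for them $\delta(wy_n)\leq1+2|S|\,\|y_n-x_n\|$ is bounded. Thus \eqref{eq:minimal} gives in the limit
\[
\sum_{s\in S}\Big\|\frac{b(s)+\pi(h)b(s)}2\Big\|=\delta\Big(\frac{o+ho}2\Big)\geq1=\sum_{s\in S}\|b(s)\|.
\]
By strict convexity, $\pi(h)b(s)=b(s)$ for all $s\in S$.

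Now let $I$ and $J$ be any disjoint finite sets, where we may assume $|I|\geq2$, and let $h\in\Gamma_J$. By the cocycle identity $b(gg')=b(g)+\pi(g)b(g')$, the elements $g\in\Gamma_I$ with $\pi(h)b(g)=b(g)$ form a subgroup. Since $b(wsw^{-1})=\pi(w)b(s)$, the first case shows that it contains $wSw^{-1}$ whenever $w\{1,2\}\subset I$. So it is all of $\Gamma_I$.

(iii) Partition $[n]$ into pairs $I_1,\dots,I_{n/2}$ and put $y_n=\mu_{I_1}\cdots\mu_{I_{n/2}}x_n$. Each factor moves $x_n$ by the same bounded distance, so $\|y_n-x_n\|=O(n)$ and \eqref{eq:minimal} applies for large $n$. We have $wy_n=\mu_{wI_1}\cdots\mu_{wI_{n/2}}x_n$, and the factors commute. A factor $\mu_I$ with $I\cap\{1,2\}=\emptyset$ does not increase $\delta$, so it may be dropped in an upper estimate. If $1$ and $2$ lie in different pairs $\{1,i\}$ and $\{2,j\}$ of the partition $(wI_k)_k$, this gives
\[
\delta(wy_n)\leq\delta(\mu_{\{1,i\}}\mu_{\{2,j\}}x_n)=\delta(\mu_{\{1,3\}}\mu_{\{2,4\}}x_n).
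\]
The remaining permutations have proportion $1/(n-1)$, and for them $\delta(wy_n)\leq\delta(\mu_{\{1,2\}}x_n)$ is bounded. Passing to the limit in \eqref{eq:minimal} yields (iii).
\end{proof}

\subsection{Bounded orbits}

We keep the action of Proposition \ref{prop:limit} and write $\ell(g)=\|b(g)\|$. This function is symmetric, subadditive and invariant under conjugation by $W$.

\begin{lem}\label{lem:disjoint}
There is $\kappa>1$ with the following property. If $g\in\Gamma_I$, $h\in\Gamma_J$ and $I\cap J=\emptyset$, then $\ell(g)\leq\ell(gh)$. If moreover $\ell(g)=\ell(h)$, then $\kappa\,\ell(g)\leq\ell(gh)$.
\end{lem}
\begin{proof}
Put $u=b(g)$ and $v=b(h)$. By Proposition \ref{prop:limit}(ii) we have $b(gh)=u+v$ and $Q_Ju=u$. The restriction of $Q_J\circ b$ to the perfect group $\Gamma_J$ is a homomorphism, so $Q_Jv=0$. Hence $\|u\|\leq\|u+tv\|$ for all real $t$, which gives the first claim.

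Suppose that $\|u\|=\|v\|>0$ and put $r=\|u+v\|$, so that $\|u\|\leq r\leq2\|u\|$. The vectors $u/r$ and $(u+v)/r$ lie in the unit ball at distance at least $1/2$. By uniform convexity, $\|u\|\leq\|u+v/2\|\leq r/\kappa$, where $\kappa>1$ depends only on $Y$.
\end{proof}

The next proposition is the only place where we use that $d\geq2$.

\begin{prop}\label{prop:bounded}
The function $\ell$ is bounded on $\Gamma_I$ for every finite set $I$.
\end{prop}
\begin{proof}
Write $\Omega=\Omega_1\times\Omega_2$ with $\Omega_1=\Cant$ and $\Omega_2=\Cant^{d-1}$. Let $K^1_I$ be the labelled Brin--Thompson group of $\Omega_1\times I$, and let $M^1_I=C(\Omega_2,K^1_I)$. The group $M^1_I$ embeds in $\Gamma_I$, preserving the $\Omega_2$-coordinate, and it contains $K^1_I$ as the constant functions. Define $K^2_I\subset M^2_I\subset\Gamma_I$ by exchanging the two factors.

\emph{Step 1: $\ell$ is bounded on $M^1_I$ and on $M^2_I$.} Choose a finite set $\tilde I\supset I$ and identify it with $I\times\{0,1,2\}$ so that $I=I\times\{0\}$. Let $g\in M^1_I$ be constant on each piece of the clopen partition $\Omega_2=B_1\sqcup\dots\sqcup B_r$, and let $g'$ be the copy of $g$ over $I\times\{1\}$. Choose an admissible homeomorphism $t_0$ of $\Omega_2\times\{0,1,2\}$ which maps $B_j\times\{0\}$ onto $B_j\times\{0,1\}$ for every $j$. Then $t=\mathrm{id}_{\Omega_1\times I}\times t_0$ belongs to $K^2_{\tilde I}$, and $tgt^{-1}=gg'$. Since $g'$ is conjugate to $g$ under $W$, Lemma \ref{lem:disjoint} gives $\kappa\,\ell(g)\leq\ell(g)+2\ell(t)$, that is,
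\begin{equation}\label{eq:doubling}
\ell(g)\leq\frac{2\,\ell(t)}{\kappa-1}.
\end{equation}
For $g\in K^1_I$ we may take $r=1$, and then $t$ does not depend on $g$. So $\ell$ is bounded on $K^1_I$ for every $I$, and by symmetry on $K^2_I$ for every $I$. In particular it is bounded on $K^2_{\tilde I}$, and \eqref{eq:doubling} now shows that it is bounded on $M^1_I$. The case of $M^2_I$ is symmetric.

\emph{Step 2: $\ell$ is bounded on $\Gamma_{\{1\}}$.} As $C(\Omega,\Lambda)\subset M^1_{\{1\}}$, it is enough to consider $g\in V_\Omega$. Such an element is given by canonical maps $P_j\times R_j\to P_j'\times R_j'$, $j=1,\dots,r$, where $P_j,P_j'\subset\Omega_1$ and $R_j,R_j'\subset\Omega_2$ are bricks. Choose pairwise disjoint bricks $D_1,\dots,D_r\subset\Omega_1$ and factor these maps as
\[
P_j\times R_j\longrightarrow D_j\times R_j\longrightarrow D_j\times R_j'\longrightarrow P_j'\times R_j'.
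\]
At each stage the $r$ bricks are disjoint, so the arrows define three admissible maps between subsets of $\Omega\times\{1\}$.

The first of them preserves the $\Omega_2$-coordinate. Over each piece of a sufficiently fine clopen partition of $\Omega_2$, it is a fixed admissible map between two, possibly empty, subsets of $\Omega_1\times\{1\}$. These are proper subsets of $\Omega_1\times\{1,2\}$, so the first map extends to some $g_1\in M^1_{\{1,2\}}$. In the same way the other two extend to $g_2\in M^2_{\{1,2\}}$ and $g_3\in M^1_{\{1,2\}}$, all with trivial labels. Then $g_3g_2g_1=gh$ for some $h\in\Gamma_{\{2\}}$. By Lemma \ref{lem:disjoint}, $\ell(g)\leq\ell(g_1)+\ell(g_2)+\ell(g_3)$, which is bounded by Step 1.

Finally, every $\Gamma_I$ with $I\neq\emptyset$ is conjugate to $\Gamma_{\{1\}}$ in $\Gamma_\infty$.
\end{proof}

\subsection{The fixed point theorem}

\begin{lem}\label{lem:transverse}
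Let $U=U_1\sqcup U_2$ be a partition into compact open sets, and put $H=\Gamma_{U_1}\times\Gamma_{U_2}$. Call a clopen set $D\subset U$ \emph{transverse} if it meets both $U_1$ and $U_2$ and contains neither. For every isometric representation of $\Gamma_U$ on a ucus space and every transverse $D$,
\[
Q_HQ_{\Gamma_D}=Q_{\Gamma_U}.
\]
\end{lem}
\begin{proof}
The transverse sets form a single $H$-orbit. So if $\xi$ is $H$-invariant, Lemma \ref{lem:compress} shows that $Q_{\Gamma_D}\xi$ is fixed by $\Gamma_{D'}$ for every transverse $D'\supset D$. Splitting each $U_i\setminus D$ into two non-empty clopen pieces, we find two such sets $D'$ which cover $U$. By Lemma \ref{lem:generation}(ii), $Q_{\Gamma_D}\xi$ is fixed by $\Gamma_U$. Hence $Q_{\Gamma_D}Q_H=Q_{\Gamma_U}$. Apply this identity to the dual representation and take adjoints.
\end{proof}

\begin{thm}\label{thm:brin}
For every $d\geq2$ and every finitely generated group $\Lambda$, the group $dV(\Lambda)$ has property \pF{\SR}, and hence property \pT{\SR}.
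\end{thm}
\begin{proof}
Suppose not. By Proposition \ref{prop:BFGM}(ii) there is an action without fixed point on a ucus space, and we take $Y$, $\pi$ and $o$ from Proposition \ref{prop:limit}. By Proposition \ref{prop:bounded}, the orbit $\Gamma_{[4]}o$ is bounded, so its circumcentre $c$ is fixed by $\Gamma_{[4]}$. After replacing $c$ with $c+Q_{[4]}(o-c)$, the vector $v=o-c$ satisfies $Q_{[4]}v=0$. For $g\in\Gamma_{[4]}$ we have $go=c+\pi(g)v$ and $b(g)=\pi(g)v-v$. In particular, $v$ is $W_4$-invariant.

By Proposition \ref{prop:limit}(ii), the vector $v-\pi(g)v$ is $\Gamma_{\{3,4\}}$-invariant for all $g\in\Gamma_{\{1,2\}}$. Hence so is $v-Q_{\{1,2\}}v$. Thus $v$ is the sum of a $\Gamma_{\{1,2\}}$-invariant vector and a $\Gamma_{\{3,4\}}$-invariant vector. Apply Lemma \ref{lem:transverse} to each summand, with $U_1=\Omega\times\{1,3\}$ and $U_2=\Omega\times\{2,4\}$. We obtain
\[
Q_{\{2,4\}}Q_{\{1,3\}}v=Q_{[4]}v=0.
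\]

Given $\varepsilon>0$, choose a finitely supported probability measure $\mu$ on $\Gamma_{\{1,3\}}$ with $\|\pi(\mu)v-Q_{\{1,3\}}v\|\leq\varepsilon$. Both $v$ and $Q_{\{1,3\}}v$ are fixed by $(1\,3)$, so by averaging we may take $\mu$ balanced. Conjugating, we also have $\|\pi(\mu_{\{2,4\}})v-Q_{\{2,4\}}v\|\leq\varepsilon$. Since $\pi(\mu)$ commutes with $Q_{\{2,4\}}$,
\[
\|\mu_{\{1,3\}}\mu_{\{2,4\}}o-c\|=\|\pi(\mu)\pi(\mu_{\{2,4\}})v\|\leq\varepsilon+\|Q_{\{2,4\}}\pi(\mu)v\|\leq2\varepsilon.
\]
As $\delta(c)=0$, it follows that $\delta(\mu_{\{1,3\}}\mu_{\{2,4\}}o)\leq4|S|\varepsilon$. For small $\varepsilon$ this contradicts Proposition \ref{prop:limit}(iii).
\end{proof}

\section{Property \pT{\E} for groups of affine transformations}

In this section we attach a finitely generated group of affine transformations to any vector in a uniformly bounded representation. We show that property \pT{X} for this group is decided by the behaviour of matrix coefficients along a single ray of translations, and then give two situations in which this behaviour can be controlled. From now on $\Omega=\Cant^2$, with its uniform product measure $\beta$, and
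\[
\Gamma=2V(\F_2),
\]
where $\F_2$ is the free group of rank two. We fix the brick $B=0\Cant\times\Cant$.

\subsection{The construction}\label{sec:construction}

We start from the following data:
\begin{itemize}
\item an exponent $1<p<\infty$;
\item a complex Banach space $E_0$, a countable group $\Lambda_0$ of invertible operators on $E_0$ of norm at most $L$, and a non-zero vector $a\in E_0$;
\item a countable algebraically closed field $\K\subset\CC$ which is stable under complex conjugation and contains $2^{1/p}$.
\end{itemize}
Let $\mathbb T_\K$ be the group of elements of $\K$ of modulus one. Enlarging $\Lambda_0$, we assume that it contains the scalars $\mathbb T_\K$. Elementary geometry shows that
\begin{equation}\label{eq:two}
\text{every }c\in\K\text{ with }|c|\leq2\text{ is a sum of two elements of }\mathbb T_\K.
\end{equation}

Choose a free subgroup $\F_\infty\subset\F_2$ of infinite rank and let it act on $E_0$ through a surjection onto $\Lambda_0$. Inducing, we get a representation of $\F_2$ on $E_1=\ell^p(\F_2/\F_\infty;E_0)$ by operators of norm at most $L$. It contains $E_0$ as an $\F_\infty$-subrepresentation. Let $A_1\subset E_1$ be the additive group generated by the orbit $\F_2a$. By \eqref{eq:two}, it is the $\K$-linear span of this orbit.

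The group $\Gamma$ acts on $E=L^p(\Omega,\beta;E_1)$, again by operators of norm at most $L$. Here $C(\Omega,\F_2)$ acts pointwise, and $g\in2V$ acts by the isometry
\[
(g\cdot f)(\omega)=\Big(\frac{d\,g_*\beta}{d\beta}(\omega)\Big)^{1/p}f(g^{-1}\omega).
\]
The derivative is locally constant with values in $2^{\Z}$. Hence the additive group $A=C(\Omega,A_1)$ of locally constant functions is a $\Gamma$-invariant subgroup of $E$. We set
\[
G=A\rtimes\Gamma.
\]

\begin{lem}\label{lem:G}
The group $G$ is generated by $\Gamma$ and $a1_B$, and so it is finitely generated. It acts on $E$ by affine $L$-Lipschitz maps with unbounded orbits.
\end{lem}
\begin{proof}
The subgroup generated by the $\Gamma$-orbit of $a1_B$ contains $A_11_B$. For any brick $B'\neq\Omega$, an element of $2V$ extending the canonical map $B\to B'$ takes $A_11_B$ onto $A_11_{B'}$. These groups generate $A$. The action is $(v,\gamma)x=\gamma\cdot x+v$, and it contains non-zero translations.
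\end{proof}

\subsection{A criterion for invariant vectors}

Let $\pi$ be an isometric representation of $G$ on a ucus space $X$. Given a $\Gamma$-invariant unit vector $\xi$, let $\xi^*$ be its norming functional. It is unique, hence $\Gamma$-invariant. For $v\in A$ we put
\[
\varphi(v)=\langle\pi(v)\xi,\xi^*\rangle\qquad\text{and}\qquad\psi(v)=\|\pi(v)\xi-\xi\|.
\]
Both functions are constant on $\Gamma$-orbits, $\psi$ is subadditive, and $\varphi\geq1-\psi$. By uniform convexity there is $\eta>0$, depending only on $X$, such that
\begin{equation}\label{eq:eta}
\varphi(v)\geq1-\eta\quad\Longrightarrow\quad\psi(v)\leq\tfrac14.
\end{equation}
Write $\K_+=\K\cap(0,\infty)$. Let $t\in\K_+$, and let $f\in C(\Omega,\K)$ be supported in $B$ with $|f|\leq2t$. By \eqref{eq:two}, the function $fa$ is a sum of two elements of the $C(\Omega,\F_2)$-orbit of $ta1_B$. Therefore
\begin{equation}\label{eq:dominate}
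\psi(fa)\leq2\,\psi(ta1_B).
\end{equation}

\begin{prop}\label{prop:criterion}
\begin{enumerate}[(i)]
\item If $\pi$ has almost invariant vectors, then for every $\varepsilon>0$ there is a $\Gamma$-invariant unit vector $\xi$ with $\psi(a1_B)\leq\varepsilon$.
\item If there is a $\Gamma$-invariant unit vector $\xi$ such that $\varphi(ta1_B)\geq1-\eta$ for arbitrarily large $t\in\K_+$, then $X^G\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Let $(\xi_n)$ be almost invariant unit vectors. By Theorem \ref{thm:brin}, $\Gamma$ has property \pT{X}, so the distance from $\xi_n$ to $X^\Gamma$ tends to zero. Take for $\xi$ a $\Gamma$-invariant unit vector close to $\xi_n$, for large $n$.

(ii) For a non-empty proper clopen set $U\subset\Omega$, let $A_U$ be the group of all $fa$ with $f\in C(\Omega,\K)$ supported in $U$. These subgroups are conjugate under $2V$. By \eqref{eq:eta} and \eqref{eq:dominate}, we have $\psi\leq1/2$ on $A_B$. Hence $\zeta=Q_{A_B}\xi$ satisfies $\|\zeta-\xi\|\leq1/2$, and $\zeta\neq0$.

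Let $D$ be a non-empty proper clopen subset of $B^c$, let $h\in\F_2$, and let $h_D\in C(\Omega,\F_2)$ be equal to $h$ on $D$ and trivial elsewhere. The group $h_D\cdot A_{B\cup D}$ contains $A_B$ and is conjugate to it under $\Gamma$. By Lemma \ref{lem:compress}, it fixes $\zeta$. In particular, $\zeta$ is fixed by $(ha)1_D$. These elements generate $C(B^c,A_1)$.

Applying Lemma \ref{lem:compress} along the chain $B\subset B\cup D\supset D\subset B^c$, we see that also $\zeta=Q_{A_{B^c}}\xi$. So the same argument shows that $\zeta$ is fixed by $C(B,A_1)$. Thus $\zeta$ is $A$-invariant, and $\zeta=Q_A\zeta=Q_A\xi$. As $\Gamma$ normalizes $A$ and fixes $\xi$, it fixes $\zeta$.
\end{proof}

\subsection{Unstable vectors}

\begin{defn}\label{def:unstable}
A non-zero vector $a\in E_0$ is \emph{unstable} for $\Lambda_0$, with ratio $\lambda>1$, if there are sequences $(x_i)$ and $(y_j)$ in $E_0$ such that
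\[
x_i+y_j\in\Lambda_0a\quad\text{for }i\leq j,\qquad x_i+y_j\in\lambda\,\Lambda_0a\quad\text{for }i>j.
\]
\end{defn}

\begin{thm}\label{thm:unstable}
Suppose that $a$ is unstable for $\Lambda_0$ with ratio $\lambda$, and choose $\K$ so that $\lambda\in\K$. Then $G$ has property \pT{\SR}.
\end{thm}
\begin{proof}
Replacing $x_i$ with $x_i+y_1$ and $y_j$ with $(x_1+y_j)-(x_1+y_1)$, we may assume that all $x_i$ and $y_j$ belong to $A_1$. Let $\pi$ be an isometric representation with almost invariant vectors on a ucus space $X$. By Proposition \ref{prop:criterion}(i), there is a $\Gamma$-invariant unit vector $\xi$ with $\varphi(a1_B)\geq1-\eta$.

Fix $t\in\K_+$, and consider the unit vectors $u_i=\pi(tx_i1_B)\xi\in X$ and $u_j^*=\pi(ty_j1_B)^*\xi^*\in X^*$. Since $\varphi$ is constant on $\Gamma$-orbits,
\[
\langle u_i,u_j^*\rangle=\varphi\big(t(x_i+y_j)1_B\big)=
\begin{cases}\varphi(ta1_B)&\text{if }i\leq j,\\ \varphi(\lambda ta1_B)&\text{if }i>j.\end{cases}
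\]
By reflexivity, the two sequences have weak cluster points $u\in X$ and $u^*\in X^*$. Then $\langle u_i,u^*\rangle=\varphi(ta1_B)$ for all $i$, and $\langle u,u_j^*\rangle=\varphi(\lambda ta1_B)$ for all $j$. Hence
\[
\varphi(ta1_B)=\langle u,u^*\rangle=\varphi(\lambda ta1_B).
\]
By induction, $\varphi(\lambda^na1_B)=\varphi(a1_B)\geq1-\eta$ for all $n$. Proposition \ref{prop:criterion}(ii) and Remark \ref{rk:weak} complete the proof.
\end{proof}

\subsection{Uniformly curved spaces}

For a Banach space $X$, let $\Delta_X(\varepsilon)$ be the supremum of the norms of $T\otimes\mathrm{id}_X$ on $L^2(X)$, where $T$ ranges over the operators on an $L^2$-space which have norm at most $\varepsilon$ and are contractive on $L^1$ and on $L^\infty$. Following Pisier \cite{Pis}, $X$ is \emph{uniformly curved} if $\Delta_X(\varepsilon)\to0$ as $\varepsilon\to0$. This property passes to isomorphic spaces, subspaces and quotients. It holds for complex interpolation spaces between a Hilbert space and any Banach space, and it implies superreflexivity \cite{Pis}.

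\begin{thm}\label{thm:curved}
Let $2<p<\infty$, and let $G$ be the group constructed from $E_0=\CC$, $\Lambda_0=\mathbb T_\K$ and $a=1$. Then $G$ has property \pT{X} for every uniformly curved space $X$, and it acts by affine isometries and with unbounded orbits on $L^p[0,1]$.
\end{thm}
\begin{proof}
Here $L=1$ and $E=L^p(\Omega;\ell^p)$ is isometric to $L^p[0,1]$, so the second claim is Lemma \ref{lem:G}. Let $\pi$ be an isometric representation with almost invariant vectors on a uniformly curved ucus space $X$. Choose a $\Gamma$-invariant unit vector $\xi$ with $\psi(a1_B)\leq\eta/5$, and fix $R\geq1$.

Let $n$ be a power of $2$. Cut $B$ into bricks $B_1,\dots,B_n$ of equal measure, and put $M=\lceil Rn^{1/p}\rceil$. Consider the commuting isometries $T_i=\pi(a1_{B_i})$ and the operators
\[
P_1=\prod_{i=1}^n\frac{1+T_i}2,\qquad P_2=\frac1n\sum_{i=1}^nT_i^M.
\]
Under the representation of $\Z^n$ defined by the $T_i$, the operator $\frac12(P_2-1)P_1$ is the image of a real function $f$ with $\|f\|_1\leq1$. For $\vartheta\in[-\pi,\pi]^n$ of Euclidean norm $|\vartheta|$,
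\[
|\hat f(\vartheta)|\leq\frac1{2n}\sum_iM|\vartheta_i|\cdot\prod_i\cos\frac{\vartheta_i}2\leq\frac{M|\vartheta|}{2\sqrt n}\,e^{-|\vartheta|^2/8}\leq\frac M{\sqrt n}.
\]
By transference \cite{CW}, the norm of $f$ in an isometric representation of $\Z^n$ on $X$ is at most its norm as a convolution operator on $\ell^2(\Z^n;X)$. Thus $\|(P_2-1)P_1\|\leq2\Delta_X(M/\sqrt n)$. Since $p>2$, this is at most $\eta/5$ for large $n$.

The vector $P_1\xi$ is an average of vectors $\pi(a1_D)\xi$ with $D\subset B$. So \eqref{eq:dominate} gives $\|P_1\xi-\xi\|\leq2\eta/5$, and
\[
\|P_2\xi-\xi\|\leq\|(P_2-1)P_1\xi\|+2\|P_1\xi-\xi\|\leq\eta.
\]
Each $Ma1_{B_i}$ lies in the $2V$-orbit of $ta1_B$, where $t=Mn^{-1/p}\in\K_+$ and $t\geq R$. Hence $\varphi(ta1_B)=\langle P_2\xi,\xi^*\rangle\geq1-\eta$. As $R$ was arbitrary, we conclude by Proposition \ref{prop:criterion}(ii) and Remark \ref{rk:weak}.
\end{proof}

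\section{Property \pT{\SR} without fixed points}

It remains to produce unstable vectors. For each pair $(i,j)$ we introduce a free generator whose task is to map $a$ to a multiple of $x_i+y_j$. Both of our examples are obtained from one family of non-singular Bernoulli actions of the resulting free group. Actions of this type were studied by Vaes and Wahl \cite{VW}.

\subsection{Bernoulli actions of a free group}\label{sec:bernoulli}

Fix $1<p<\infty$. Let $(Z,\nu)$ be a standard probability space carrying independent uniform signs $r_i$, $r_j'$, for $i,j\in\N$. For $|\sigma|\leq1/4$, the function $1+\frac14(r_i+r_j')+\sigma r_ir_j'$ is at least $1/4$. The $p$-th power of its $L^p$-norm has derivative $p\,k(\sigma)$ in $\sigma$, where
\begin{align*}
k(\sigma)&=\int r_ir_j'\big(1+\tfrac14(r_i+r_j')+\sigma r_ir_j'\big)^{p-1}d\nu\\
&=\tfrac14\Big[(\tfrac32+\sigma)^{p-1}+(\tfrac12+\sigma)^{p-1}-2(1-\sigma)^{p-1}\Big].
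\end{align*}
The function $k$ is strictly increasing and $k(-1/4)<0<k(1/4)$. So it has a unique zero $\sigma_p$, at which the norm has a strict minimum. We have $\sigma_2=0$. If $p\neq2$ then $\sigma_p\neq0$, because $x\mapsto x^{p-1}$ is strictly convex or strictly concave.

Let $\Sigma=\N\times\N$. For $s=(i,j)\in\Sigma$, put $\sigma(s)=\sigma_p$ if $i\leq j$ and $\sigma(s)=0$ if $i>j$, and set
\[
\zeta_s=1+\tfrac14(r_i+r_j')+\sigma(s)r_ir_j',\qquad c_s=\|\zeta_s\|_p,\qquad z_s=\zeta_s/c_s.
\]
Thus $c_s$ takes one value $c_-$ for $i\leq j$ and one value $c_+$ for $i>j$, and $c_-<c_+$ if $p\neq2$.

Let $F$ be the free group on $\Sigma$. For $g\in F$, put $z_g=z_s$ if the reduced word of $g$ begins with the letter $s\in\Sigma$. If $g=e$, or if $g$ begins with the inverse of such a letter, put $z_g=1$. Define probability measures on $Z^F$ by
\[
m_g=\bigotimes_{h\in F}z_{h^{-1}g}^p\,\nu.
\]
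For the shift $(g\omega)_h=\omega_{g^{-1}h}$ we have $g_*m_e=m_g$. In the Cayley tree, whose edges are the pairs $\{h,hs\}$, the first letter of $h^{-1}g$ records the first step from $h$ towards $g$. Hence $z_{h^{-1}g}=z_{h^{-1}}$ unless $h$ lies on the geodesic $[e,g]$. So $m_g$ is equivalent to $m_e$, and
\[
a_g(\omega):=\Big(\frac{dm_g}{dm_e}(\omega)\Big)^{1/p}=\prod_{h\in[e,g]}\frac{z_{h^{-1}g}(\omega_h)}{z_{h^{-1}}(\omega_h)}.
\]
The formula $\varrho_0(g)f=a_g\cdot(f\circ g^{-1})$ defines an isometric representation of $F$ on the complex space $L^p(Z^F,m_e)$. The constant function $a=1$ satisfies $\varrho_0(g)a=a_g$, and $a_s(\omega)=z_s(\omega_e)$ for $s\in\Sigma$. We shall need the matrix coefficient
\begin{equation}\label{eq:Phi}
\Phi(g)=\int a_g\,dm_e=\prod_{h\in F}\int_Zz_{h^{-1}g}\,z_{h^{-1}}^{p-1}\,d\nu,
\end{equation}
in which the factors with $h\notin[e,g]$ are equal to one.

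\begin{lem}\label{lem:Phi}
\begin{enumerate}[(i)]
\item For each $g\in F$, the function $s=(i,j)\mapsto c_s\Phi(gs)$ on $\Sigma$ is the sum of a function of $i$ and a function of $j$.
\item If $p=2$, then $0\leq\Phi(g)\leq\theta^{|g|/2}$, where $\theta=17/18$ and $|g|$ is the word length.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We have $z_{h^{-1}gs}=z_{h^{-1}g}$ for all $h\neq g$. For $h=gs$ both sides equal $1$, and for the other $h$ the two words have the same first letter. By \eqref{eq:Phi}, $c_s\Phi(gs)$ is therefore a number independent of $s$ times
\[
\int\zeta_sz^{p-1}d\nu=\int\big(1+\tfrac14r_i+\tfrac14r_j'\big)z^{p-1}d\nu+\sigma(s)\int r_ir_j'z^{p-1}d\nu,
\]
where $z=z_{g^{-1}}$. It suffices to show that the last term vanishes. If $z=1$, or if $z=z_{s'}$ with $s'\neq s$, then $z$ does not involve one of the signs $r_i$, $r_j'$, and the integral is zero. If $z=z_s$, the term is a multiple of $\sigma(s)k(\sigma(s))=0$.

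(ii) Now $c_s^2=9/8$. Hence $\int z_s\,d\nu=\sqrt{8/9}\leq\theta$, and $\int z_sz_{s'}\,d\nu\leq\frac89\cdot\frac{17}{16}=\theta$ for $s\neq s'$. All factors in \eqref{eq:Phi} lie in $[0,1]$. If $\{h,hs\}$, with $s\in\Sigma$, is an edge of $[e,g]$, then exactly one of the words $h^{-1}g$ and $h^{-1}$ begins with $s$. So the factor at $h$ is at most $\theta$. There are $|g|$ edges, and each vertex $h$ arises from at most two of them.
\end{proof}

\subsection{Hilbert spaces}

We perturb $\varrho_0$ by operators of rank one. That such perturbations can stay uniformly bounded along a tree is the phenomenon behind the representations of Pytlik and Szwarc \cite{PS}.

\begin{thm}\label{thm:hilbert}
For every $\varepsilon>0$ there is a finitely generated group with property \pT{\SR} which acts on a Hilbert space by affine $(1+\varepsilon)$-Lipschitz maps with unbounded orbits.
\end{thm}
\begin{proof}
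Take $p=2$ and $E_0=L^2(Z^F,m_e)$, so that $\varrho_0$ is unitary. Put $K=\sum_{m\geq1}\theta^{m/2}$. Choose $0<\tau\leq1/(2K)$ with $2(1+2K)\tau\leq\varepsilon$, and set $\lambda=1+\tau$. Let $P$ be the orthogonal projection onto $\CC a$, and let $D=1-P+\lambda^{-1}P$. Define a representation $\varrho$ of $F$ on the generators $s=(i,j)$ by
\[
\varrho(s)=\varrho_0(s)\quad\text{if }i\leq j,\qquad\varrho(s)=\varrho_0(s)D\quad\text{if }i>j.
\]
Then $a_s=\varrho(s)a$ for $i\leq j$, and $a_s=\lambda\varrho(s)a$ for $i>j$. On the other hand,
\[
a_s(\omega)=\sqrt{8/9}\,\big(1+\tfrac14r_i(\omega_e)+\tfrac14r_j'(\omega_e)\big)
\]
is of the form $x_i+y_j$. So $a$ is unstable for $\Lambda_0=\varrho(F)$.

We claim that $\|\varrho(g)\|\leq1+\varepsilon$ for all $g$. Let $g=l_1\cdots l_n$ be a reduced word. Expanding the definition, we get
\[
\varrho(g)=D_0\,\varrho_0(l_1)\,D_1\,\varrho_0(l_2)\cdots\varrho_0(l_n)\,D_n.
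\]
Here $D_k$ is the product of at most one factor $D$, coming from $l_k$, and at most one factor $D^{-1}$, coming from $l_{k+1}$. Thus $D_k=1+\tau_kP$ with $|\tau_k|\leq\tau$. Let $u_k=\varrho_0(l_1\cdots l_k)a$, and let $P_k$ be the orthogonal projection onto $\CC u_k$. Then
\[
\varrho(g)\varrho_0(g)^{-1}=(1+\tau_0P_0)(1+\tau_1P_1)\cdots(1+\tau_nP_n).
\]
Let $J\colon\CC^{n+1}\to E_0$ map the $k$-th basis vector to $u_k$, and let $T=\mathrm{diag}(\tau_0,\dots,\tau_n)$. Let $N$ be the strictly upper triangular matrix with entries $N_{kl}=\langle u_l,u_k\rangle$ for $k<l$. Multiplying out the product and collecting the terms with $m$ projections gives
\[
\varrho(g)\varrho_0(g)^{-1}=1+\sum_{m\geq1}JT(NT)^{m-1}J^*.
\]
By Lemma \ref{lem:Phi}(ii), $|N_{kl}|\leq\theta^{(l-k)/2}$. Hence $\|N\|\leq K$ and $\|J\|^2=\|1+N+N^*\|\leq1+2K$. It follows that
\[
\|\varrho(g)\|\leq1+\frac{(1+2K)\tau}{1-K\tau}\leq1+\varepsilon,
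\]
as claimed.

Now apply the construction of Section \ref{sec:construction} with $p=2$, $L=1+\varepsilon$ and $\lambda\in\K$. The space $E$ is a Hilbert space, and the result follows from Lemma \ref{lem:G} and Theorem \ref{thm:unstable}.
\end{proof}

\begin{rk}
These groups do not have strong property $(\mathrm T)$ in the sense of \cite{Laf1}. Indeed, the affine action is the restriction to $E\times\{1\}$ of a linear representation on the Hilbert space $E\oplus\CC$ whose norm grows at most linearly. Strong property $(\mathrm T)$ would provide an invariant vector in $E\times\{1\}$.
\end{rk}

\begin{rk}
Take as generators of $G$ a fixed finite generating set of $\Gamma$ together with $a1_B$. The proof of Theorem \ref{thm:unstable} bounds the Kazhdan constant of $G$ from below in terms of that of $\Gamma$ alone, and so independently of $\varepsilon$. Hence the size of the perturbations allowed in the theorem of Fisher and Margulis \cite{FM} cannot be bounded from below in terms of the Kazhdan constant and the number of generators.
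\end{rk}

\subsection{Quotients of $L^p$}

\begin{thm}\label{thm:quotient}
Let $1<p<\infty$, $p\neq2$. There is a finitely generated group with property \pT{\SR} which acts by affine isometries and with unbounded orbits on a quotient of $L^p[0,1]$.
\end{thm}
\begin{proof}
We use the notation of Section \ref{sec:bernoulli}, and write $v_{ij}=c_sa_s$ for $s=(i,j)$. Let $Y_0\subset L^p(Z^F,m_e)$ be the closed linear span of the vectors
\[
\varrho_0(g)\big(v_{ij}-v_{i1}-v_{1j}+v_{11}\big),\qquad g\in F,\ i,j\in\N.
\]
By Lemma \ref{lem:Phi}(i), all these vectors have integral zero. Since $a$ has integral one, its image in $E_0=L^p(Z^F,m_e)/Y_0$ is non-zero. The subspace $Y_0$ is invariant, so $F$ acts on $E_0$ through a group $\Lambda_0$ of isometries.

Put $x_i=v_{i1}/c_-$ and $y_j=(v_{1j}-v_{11})/c_-$. In $E_0$ we have
\[
x_i+y_j=\frac{c_s}{c_-}\,\varrho_0(s)a,\qquad s=(i,j).
\]
Thus the image of $a$ is unstable for $\Lambda_0$, with ratio $\lambda=c_+/c_->1$. Apply the construction of Section \ref{sec:construction} with $L=1$ and $\lambda\in\K$. The space $E=L^p(\Omega;\ell^p(E_0))$ is isometrically a quotient of $L^p(\Omega;\ell^p(L^p(Z^F,m_e)))$, which is isometric to $L^p[0,1]$. The result follows from Lemma \ref{lem:G} and Theorem \ref{thm:unstable}.
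\end{proof}

\begin{rk}
Passing to a quotient is essential for this argument. The space $L^p$ is stable \cite{KM}, so a group of isometries of $L^p$ has no unstable vectors. We leave open whether \pT{\SR} implies \pF{L^p} for $2<p<\infty$. By Theorem \ref{thm:curved}, a proof of such an implication would have to involve superreflexive spaces which are not uniformly curved. We also leave open whether there are finitely presented groups as in Theorems \ref{thm:hilbert} and \ref{thm:quotient}.
\end{rk}

\subsection{Symmetrized pseudofunction algebras}

For a class $\E$ of complex reflexive spaces, $F^*_\E(G)$ is the completion of $\ell^1(G)$ for the supremum of the operator norms in all isometric representations on spaces in $\E$ and in their duals. A unital Banach algebra has property \pT{\E} if, in each essential contractive bimodule belonging to $\E$, every almost central net of unit vectors is asymptotic to a net of central vectors. Elki\ae r and Pooya \cite{EP} proved that $F^*_\E(G)$ has property \pT{\E} if and only if $G$ does.

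\begin{cor}\label{cor:algebra}
Let $\E$ be as in Corollary \ref{C}. There is a finitely generated group $G$ such that
\begin{enumerate}[(i)]
\item $G$ and $F^*_\E(G)$ have property \pT{\E},
\item $G$ does not have property \pF{\E},
\item some derivation from $\CC G$ into an essential $F^*_\E(G)$-bimodule in $\E$ is not a pointwise limit of inner derivations.
\end{enumerate}
\end{cor}
\begin{proof}
Take $G=A\rtimes\Gamma$ and $E$ from Theorem \ref{thm:hilbert} or Theorem \ref{thm:quotient}, according to the assumption on $\E$. In the first case, equip $E$ with the norm $\sup_{\gamma\in\Gamma}\|\gamma\cdot x\|$. In both cases $E\in\E$ and the affine action is isometric. This gives (ii), and (i) follows from $\E\subset\SR$ and \cite{EP}.

For (iii), let $F^*_\E(G)$ act on $E$ from the left by the linear part of the action, and from the right by the trivial character. The cocycle $(v,\gamma)\mapsto v$ extends linearly to a derivation $\CC G\to E$, which is non-zero on $A$. Since $A$ acts trivially from both sides, every inner derivation vanishes on $A$.
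\end{proof}

\end{document}
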